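\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\betac}{\beta_{\mathrm c}}
\newcommand{\betasat}{\beta_{\mathrm{sat}}}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\sfe}{\mathsf{e}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\comp}{\mathrm{c}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\E}{\mathbb{E}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\title[Divergence of the Potts correlation length]{On the divergence of the correlation length\\ in Potts and Random-Cluster models}
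\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the phase transition of the Random-Cluster model on \(\mathbb Z^3\) is either discontinuous or has a divergent correlation length. This holds for every real \(q>1\) and for lattice-symmetric interactions of finite range or with exponential tails. It also covers non-planar models on \(\mathbb Z^2\). Quantitatively, the inverse correlation length just below \(\betac\) is at most a power of the critical magnetization in a large wired ball. In every dimension, we show that surface-order decay of the volume of free critical clusters forces a discontinuous transition. The main tool is a strict form of the four functions inequality, which bounds the overlap of two clusters by a free energy.
\end{abstract}

\maketitle

\section{Introduction}

There are two standard ways of saying that a phase transition is continuous. One is that the spontaneous magnetization vanishes at the transition point \(\betac\). The other is that the correlation length diverges as \(\beta\uparrow\betac\). The theory of critical phenomena takes for granted that the first property entails the second. For the Potts model and its Random-Cluster representation, this is part of the conjectured picture~\cite{Grimmett-survey}, but it has been established only in special cases.

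For Bernoulli percolation (\(q=1\)) and the Ising model (\(q=2\)), the correlation length diverges in every dimension, by the inequalities of Hammersley~\cite{Hammersley} and of Simon and Lieb~\cite{Simon,Lieb}. These inequalities cannot extend to all \(q\). Indeed, for large \(q\) the transition is discontinuous and the correlation length stays bounded~\cite{KS,LMMRS}; on \(\mathbb Z^2\) this happens for all \(q>4\)~\cite{DGHMT}. The one general result is due to Duminil-Copin, Sidoravicius and Tassion~\cite[Theorem~3]{DST}. They proved that, for the nearest-neighbor model on \(\mathbb Z^2\) and any \(q\geq1\), the usual definitions of a continuous transition are all equivalent. Their proof relies on planar duality and crossing estimates, and they point out that no robust approach is known. Continuity for \(1<q<2\) is the subject of the recent preprint~\cite{Cont}, which we do not use. For \(q>2\), we know of no result deriving the divergence of the correlation length from continuity in a non-planar model.

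Below \(\betac\), by contrast, the inverse correlation length \(\nu_\beta\) is well understood. It is positive, as shown by Duminil-Copin, Raoufi and Tassion~\cite{DRT} for finite-range interactions, and by Aoun, Ott and Velenik~\cite{AOV} for exponentially bounded ones. In the nearest-neighbor case it governs Ornstein--Zernike asymptotics~\cite{CIV} and is analytic in \(\beta\)~\cite{DG}. For infinite-range interactions it can be constant on an initial \emph{saturation} interval \((0,\betasat)\)~\cite{AIOV,AOV}. None of this determines its limit at \(\betac\). In particular, it was left open in~\cite{AOV} whether saturation has to end before \(\betac\).

\bigskip
The present paper proves that, in dimensions \(2\) and \(3\) and for every \(q>1\), a continuous transition has a divergent correlation length. The difficulty is that continuity comes with no rate. The usual finite-size criteria require the magnetization at the center of a wired ball of radius \(R\) to be smaller than a power of \(1/R\). We obtain a criterion whose threshold does not depend on \(R\).

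Here is the idea. Suppose that finite clusters are exponentially small at \(\betac\), and that the cluster of the wired boundary is sparse. Then there is a large ball that this cluster can touch without entering, at only a polynomial cost. The cluster is also hard to cut, so it has roughly \(r^2\) points or more within distance \(r\) of each of its points. When \(d\leq3\), two such sets overlap substantially after a suitable translation. For \(q>1\) overlaps create cycles, which the measure rewards, and we deduce that the two clusters must share a connection to the boundary. Hence a cluster that can cheaply avoid each of two regions can cheaply avoid their union. Applying this to the images of the ball under the lattice symmetries, we obtain a cluster that escapes from a closed cavity, which is absurd.

\medskip
Section~\ref{sec:model} sets up the model and Section~\ref{sec:results} contains the statements. The overlap inequality is proved in Section~\ref{sec:overlap}, the finite-size criterion in Section~\ref{sec:criterion}, and the main theorems in Section~\ref{sec:main}.

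\section{Model and notations}\label{sec:model}

Fix \(d\geq2\) and a real \(q>1\). Let \(\|\cdot\|\) be the Euclidean norm, \(B_r(u)=\{x\in\Zd:\|x-u\|<r\}\) and \(B_r=B_r(0)\). Let \(\calG\) be the group of signed permutations of the coordinates. An edge is \emph{inside} a set if both its endpoints belong to the set, and \emph{touches} the set if at least one does. The letters \(c,C\) denote positive constants that may change from line to line. They may depend on \(d\), \(q\), the interaction and the exponents \(\alpha,\gamma\) below, but not on \(\beta\leq\betac+1\).

\subsection{Interaction}
We assume throughout that \(J:\Zd\to\mathbb R_+\) has the following properties.
\begin{itemize}
\item \textsf{Normalization:} \(J_0=0\), \(J_{e_1}>0\) and \(\sum_xJ_x=1\).
\item \textsf{Symmetry:} \(J_{gx}=J_x\) for all \(g\in\calG\).
\item \textsf{Exponential bound:} \(J_x\leq C\sfe^{-c\|x\|}\).
\end{itemize}
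The nearest-neighbor model is included.

\subsection{Random-Cluster model}
On a finite graph with edge weights \(v_e\geq0\), the Random-Cluster measure is
\[
\phi_v(\omega)=\frac1{Z(v)}\,q^{k(\omega)}\prod_e v_e^{\omega_e},
\]
where \(k(\omega)\) is the number of clusters. The cluster of \(x\) is denoted by \(C_x\). We write \(\Phi^0_\beta\) and \(\Phi^1_\beta\) for the free and wired measures on \(\Zd\) with weights \(w_{xy}=\sfe^{\beta J_{x-y}}-1\).

For finite \(V\subset\Zd\), we represent the wired boundary by an extra vertex \(\gh\). The edge \(\{x,\gh\}\) has weight \(w_{x\gh}=\exp(\beta\sum_{y\notin V}J_{x-y})-1\). The \emph{length} \(|e|\) of \(e=\{x,y\}\) is \(\|x-y\|\), and that of \(\{x,\gh\}\) is the distance from \(x\) to \(\Zd\setminus V\). Thus
\begin{equation}\label{eq:tail}
\sum_{e\ni x,\ |e|\geq r}w_e\leq C\sfe^{-cr}\qquad(x\in V,\ r\geq0).
\end{equation}
Given a \emph{hole} \(H\subset\Zd\), let \(\Phi_{V,H}\) be the measure on this graph in which the edges touching \(H\) have weight \(0\). Set \(\Phi_V=\Phi_{V,\varnothing}\). Let \(\calC\) be the set of vertices of \(V\) connected to \(\gh\), and put
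\[
\vartheta_\beta(R)=\Phi_{B_R}(0\in\calC).
\]
This is continuous and non-decreasing in \(\beta\), and decreases to \(\Phi^1_\beta(0\lra\infty)\) as \(R\to\infty\).

We use the following standard facts; see~\cite[Chapters~3 and~4]{Grimmett}.
\begin{enumerate}
\item[(P1)] The measure \(\phi_v\) is stochastically increasing in \(v\). Conditioned on the states of some edges, it is positively associated and stochastically increasing in those states.
\item[(P2)] Let \(U\subset V\). Under \(\Phi_{V,H}\), and given the states of any edges not touching \(U\), the configuration obtained by identifying \(V\setminus U\) with \(\gh\) is dominated by \(\Phi_{U,H}\). This remains true if both measures are conditioned on a set of edges inside \(U\) being open.
\item[(P3)] Given all other edges, \(e\) is closed with probability at least \(1/(1+w_e)\). By~\eqref{eq:tail}, the probability that an open edge of length at least \(r\) touches a set \(S\) is then at most \(C|S|\sfe^{-cr}\).
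\item[(P4)] Under \(\Phi_{V,H}\), given \(\calC\), the configuration inside \(V\setminus\calC\) is dominated by \(\Phi^0_\beta\).
\item[(P5)] For \(S\subset V\), the law of \(\calC\) under \(\Phi_V(\,\cdot\mid S\cap\calC=\varnothing)\) is dominated by its law under \(\Phi_{V,S}\).
\end{enumerate}
For (P5), condition on the union \(S'\supset S\) of the clusters meeting \(S\). The remaining edges then have the same law as under \(\Phi_{V,S'}\).

\subsection{Transition point and correlation length}
Let \(\betac=\inf\{\beta:\Phi^0_\beta(0\lra\infty)>0\}\in(0,\infty)\) and
\[
m^*=\Phi^1_{\betac}(0\lra\infty).
\]
The transition is \emph{continuous} if \(m^*=0\) and \emph{discontinuous} otherwise. For \(\beta<\betac\), the inverse correlation length is
\[
\nu_\beta(x)=-\lim_{n\to\infty}\frac1n\log\Phi^0_\beta(0\lra\lfloor nx\rfloor).
\]
It is a \(\calG\)-invariant norm on \(\mathbb R^d\), and \(\Phi^0_\beta(0\lra x)\leq\sfe^{-\nu_\beta(x)}\). Its positivity follows from the sharpness theorem~\cite[Theorem~3.1]{AOV}: for \(\beta<\betac\), \(\vartheta_\beta(R)\) decays exponentially in \(R\).

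For integer \(q\), \(m^*\) is the critical spontaneous magnetization of the Potts model and \(\Phi^0_\beta(0\lra x)\) is its two-point function, both up to a factor \((q-1)/q\).

\section{Results}\label{sec:results}

\subsection{Divergence of the correlation length}
The main theorem bounds the inverse correlation length by the critical magnetization.

\begin{theorem}\label{thm:main}
There is an absolute constant \(\delta>0\) with the following property. Let \(d\in\{2,3\}\) and \(q>1\). For all sufficiently small \(\varepsilon>0\) and all \(s\in\mathbb S^{d-1}\),
\[
\nu_{\betac-\varepsilon}(s)\leq C\,\vartheta_{\betac}(\varepsilon^{-1/6})^{\delta}.
\]
Consequently,
\[
\lim_{\beta\uparrow\betac}\nu_\beta(s)\leq C\,(m^*)^\delta .
\]
In particular, if the transition is continuous, then the correlation length diverges as \(\beta\uparrow\betac\), uniformly in the direction.
\end{theorem}

The proof gives a constant \(C\) that is uniform for \(q\) in compact subsets of \((1,\infty)\). So a weakly discontinuous transition must have a large correlation length. The first inequality also shows that polynomial decay of \(\vartheta_{\betac}\) implies polynomial divergence of the correlation length. Our value of \(\delta\) is very small, and we have not tried to optimize it.

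\begin{corollary}
Let \(d\in\{2,3\}\) and \(q>1\). Then \(\beta<\betac\) if and only if \(\Phi^0_\beta=\Phi^1_\beta\) and \(\Phi^0_\beta(0\lra x)\) decays exponentially in \(\|x\|\).
\end{corollary}
\begin{proof}
The direct implication follows from sharpness. Conversely, the two properties exclude an infinite cluster under both measures, so \(\beta\leq\betac\). If \(\beta=\betac\), then \(m^*=0\), while \(\nu_{\beta'}\) is bounded away from \(0\) for \(\beta'<\betac\) by monotonicity. This contradicts Theorem~\ref{thm:main}.
\end{proof}

\subsection{End of the saturation regime}
Suppose that \(J_x=\psi(x)\sfe^{-\rho(x)}\), where \(\rho\) is a norm and \(\log\psi(x)=o(\|x\|)\). Following~\cite{AIOV,AOV}, let \(\betasat(s)\) be the infimum of the \(\beta\) for which \(\nu_\beta(s)<\rho(s)\). Theorem~\ref{thm:main} immediately answers the question of~\cite[Section~2.4.2]{AOV} for continuous transitions when \(d\leq3\).

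\begin{corollary}
Let \(d\in\{2,3\}\) and \(q>1\). If \(m^*=0\), then \(\sup_s\betasat(s)<\betac\).
\end{corollary}

\subsection{Volume of critical clusters in any dimension}
At a discontinuous transition, a cluster of volume \(n\) in the disordered phase is expected to cost a surface term \(n^{1-1/d}\). The next result shows that such a cost, and even a smaller one, is possible only if the transition is discontinuous.

\begin{theorem}\label{thm:volume}
Let \(d\geq2\) and \(q>1\). Suppose that, for some \(\alpha>1-2/d\) and all large \(n\),
\[
\Phi^0_{\betac}(|C_0|\geq n)\leq\sfe^{-n^\alpha}.
\]
Then \(m^*>0\).
\end{theorem}

\begin{remark}
We do not decide the order of the transition for any given \(q\). We also do not prove the converse of Theorem~\ref{thm:main}, or the divergence of the susceptibility. For \(d\geq4\), we obtain Theorem~\ref{thm:volume} but not the following statement.
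\end{remark}

\begin{conjecture}
In every dimension, \(m^*=0\) implies \(\lim_{\beta\uparrow\betac}\nu_\beta=0\).
\end{conjecture}

\subsection{A finite-size criterion}
Both theorems follow from one criterion. Its hypothesis says that finite clusters are small and that the boundary cluster has dimension larger than \(d/2\).

\begin{definition}
Let \(\gamma\in(0,1/2)\) and \(r_0\geq2\). We call \(\beta\leq\betac\) \emph{\((\gamma,r_0)\)-cohesive} if, for all \(r\geq r_0\), all finite \(V\supset B_{2r}\) and all \(H\),
\begin{gather}
\Phi^0_\beta(0\lra B_r^\comp)\leq\sfe^{-r^\gamma},\label{eq:C1}\\
\Phi_{V,H}\bigl(0\in\calC,\ |\calC\cap B_r|<r^{d/2+\gamma}\bigr)\leq\sfe^{-r^\gamma}.\label{eq:C2}
\end{gather}
\end{definition}

This property is preserved when \(r_0\) is increased.

\begin{theorem}\label{thm:criterion}
Let \(d\geq2\), \(q>1\) and \(\gamma\in(0,1/2)\). There exist \(\kappa=\kappa(d,\gamma)\) and \(r_*=r_*(d,\gamma,q,J)\) such that the following holds. If \(\beta\) is \((\gamma,r_0)\)-cohesive with \(r_0\geq r_*\), then, for every \(R\geq r_0^\kappa\),
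\[
\vartheta_\beta(R)\leq r_0^{-\kappa}\quad\Longrightarrow\quad\vartheta_\beta(40R)\leq\sfe^{-R^\gamma}.
\]
\end{theorem}

\section{An overlap inequality}\label{sec:overlap}

In this section the graph is any finite graph with a distinguished vertex \(\gh\), and \(\calC\) is the set of other vertices connected to \(\gh\). Let \(v^1,v^2\) be two families of weights, with edgewise maximum \(v^\vee\) and minimum \(v^\wedge\). Denote the four measures by \(\phi_1,\phi_2,\phi_\vee,\phi_\wedge\), and set
\[
I=I(v^1,v^2)=\log\frac{Z(v^\vee)Z(v^\wedge)}{Z(v^1)Z(v^2)}.
\]
The four functions theorem~\cite{AD} gives \(I\geq0\). The next result says that \(I\) is large whenever the two boundary clusters overlap, unless \(\phi_\wedge\) itself produces large clusters.

\begin{theorem}\label{thm:overlap}
For \(i=1,2\), let \(F_i\) be a set of edges with \(\phi_i(F_i\text{ open})\geq\sfe^{-T}\), and let \(\mu_i=\phi_i(\,\cdot\mid F_i\text{ open})\). For every set \(B\) of vertices other than \(\gh\) and every \(n\geq1\),
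\[
\sum_{x\in B}\mu_1(x\in\calC)\,\mu_2(x\in\calC)\leq\frac{n(I+2T)}{\log q}+\sfe^{I/2+T}\sum_{x\in B}\phi_\wedge\bigl(x\in\calC\text{ or }|C_x|>n\bigr)^{1/2}.
\]
\end{theorem}

We use the edge-by-edge (Knothe) coupling. Gozlan, Roberto, Samson and Tetali~\cite{GRST} showed that such couplings prove the four functions theorem; see also Slomka~\cite{Slomka}. What we add is to keep the slack in the lattice condition and to compare it with the overlap.

\begin{proof}
\emph{The coupling.} Enumerate the edges \(e_1,e_2,\dots\), and let \(U_1,U_2,\dots\) be independent and uniform on \((0,1)\). Define \(\omega_1,\omega_2\) recursively by
\[
\omega_i(e_j)=\mathbf 1_{\{U_j\leq p_i(j)\}},
\]
where \(p_i(j)\) is the \(\mu_i\)-probability that \(e_j\) is open given the states \(\omega_i(e_1),\dots,\omega_i(e_{j-1})\). Then \(\omega_i\) has law \(\mu_i\). By (P1), it is a non-increasing function of \((U_j)\). Write \(\calC_i=\calC(\omega_i)\). Harris' inequality for the independent variables \(U_j\) gives
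\begin{equation}\label{eq:harris}
\sum_{x\in B}\mu_1(x\in\calC)\mu_2(x\in\calC)\leq\E|\calC_1\cap\calC_2\cap B|.
\end{equation}

\emph{The slack.} Let \(\omega_\vee=\omega_1\vee\omega_2\), \(\omega_\wedge=\omega_1\wedge\omega_2\) and
\[
\Delta=k(\omega_\vee)+k(\omega_\wedge)-k(\omega_1)-k(\omega_2).
\]
Form a bipartite multigraph whose vertices are the clusters of \(\omega_1\) and the clusters of \(\omega_2\). Each cluster of \(\omega_\wedge\) gives one edge, joining the two clusters that contain it. The components of this multigraph correspond to the clusters of \(\omega_\vee\). Hence \(\Delta\) is its cycle rank, and \(\Delta\geq0\).

Suppose that \(M\) clusters of \(\omega_\wedge\) not containing \(\gh\) lie in \(\calC_1\cap\calC_2\). Then the two clusters of \(\gh\) are joined by \(M+1\) parallel edges, so \(M\leq\Delta\). With \(\mathcal A_x=\{x\in\calC\text{ or }|C_x|>n\}\), it follows that
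\begin{equation}\label{eq:count}
|\calC_1\cap\calC_2\cap B|\leq n\Delta+\sum_{x\in B}\mathbf 1_{\{\omega_\wedge\in\mathcal A_x\}}.
\end{equation}

\emph{An exponential moment.} Put \(p_\vee=\max(p_1,p_2)\) and \(p_\wedge=\min(p_1,p_2)\). For \(*\in\{1,2,\vee,\wedge\}\), let
\[
P_*=\prod_jp_*(j)^{\omega_*(e_j)}\bigl(1-p_*(j)\bigr)^{1-\omega_*(e_j)}.
\]
Then \(P_i=\mu_i(\omega_i)\) for \(i=1,2\). At each edge, the pairs \((p_\vee,\omega_\vee)\) and \((p_\wedge,\omega_\wedge)\) are the pairs \((p_1,\omega_1)\) and \((p_2,\omega_2)\) in some order. Therefore \(P_1P_2=P_\vee P_\wedge\).

Given \(U_1,\dots,U_{j-1}\), the variable \(\omega_*(e_j)\) is Bernoulli with parameter \(p_*(j)\). Integrating out the \(U_j\) in reverse order shows that, for every configuration \(\eta\),
\begin{equation}\label{eq:mart}
\E\bigl[\mathbf 1_{\{\omega_*=\eta\}}/P_*\bigr]\leq1.
\end{equation}
For each edge, \((v_e^\vee)^{\omega_\vee(e)}(v_e^\wedge)^{\omega_\wedge(e)}\geq(v^1_e)^{\omega_1(e)}(v_e^2)^{\omega_2(e)}\). Hence
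\[
\phi_\vee(\omega_\vee)\phi_\wedge(\omega_\wedge)\geq\sfe^{-I}q^\Delta\phi_1(\omega_1)\phi_2(\omega_2)\geq\sfe^{-I-2T}q^\Delta P_\vee P_\wedge.
\]
By Cauchy--Schwarz and~\eqref{eq:mart}, for every event \(\mathcal A\),
\begin{align*}
\E\bigl[q^{\Delta/2}\mathbf 1_{\{\omega_\wedge\in\mathcal A\}}\bigr]
&\leq\sfe^{I/2+T}\,\E\Bigl[\frac{\phi_\vee(\omega_\vee)}{P_\vee}\Bigr]^{1/2}\E\Bigl[\frac{\phi_\wedge(\omega_\wedge)}{P_\wedge}\mathbf 1_{\{\omega_\wedge\in\mathcal A\}}\Bigr]^{1/2}\\
&\leq\sfe^{I/2+T}\phi_\wedge(\mathcal A)^{1/2}.
\end{align*}
Taking for \(\mathcal A\) the sure event and using Jensen's inequality gives \(\E\Delta\leq(I+2T)/\log q\). Taking \(\mathcal A=\mathcal A_x\) and using \(\Delta\geq0\) bounds the expectation of each indicator in~\eqref{eq:count}. Together with~\eqref{eq:harris}, this proves the theorem.
\end{proof}

\section{The finite-size criterion}\label{sec:criterion}

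Throughout this section, \(\beta\) is \((\gamma,r_0)\)-cohesive and \(r_0\geq r_*\). We use finitely many inequalities that hold once a parameter is large. Each such parameter is at least \(r_0\), so these inequalities are ensured by the choice of \(r_*\).

\subsection{Preparations}
An unlikely connection can be made likely by opening a small set of edges. Following Grimmett and Marstrand~\cite{GM}, we call such a set a seed. For a suitable constant \(C_1\), put
\[
m(t)=(3t)^{1/\gamma},\qquad T(t)=C_1t^{2d/\gamma}.
\]

\begin{lemma}\label{lem:seed}
Let \(t\geq r_0\), \(\ell\geq2m(t)\) and \(V\supset B_{2\ell}\). Suppose that \(\Phi_{V,H}(0\in\calC)\geq\sfe^{-t}\). Then there is a set \(F\) of edges inside \(B_\ell\) such that
\[
\Phi_{V,H}(F\text{ open})\geq\sfe^{-T(t)}\quad\text{and}\quad\sum_{x\in B_\ell}\Phi_{V,H}(x\in\calC\mid F\text{ open})\geq\tfrac12\ell^{d/2+\gamma}.
\]
\end{lemma}
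\begin{proof}
Write \(\Phi=\Phi_{V,H}\) and \(m=m(t)\). Let \(\calE\) be the event that \(0\) is connected to \(B_m^\comp\) by open edges inside \(B_{2m}\). By (P3),
\[
\Phi(\calE)\geq\sfe^{-t}-Cm^d\sfe^{-cm}\geq\tfrac12\sfe^{-t}.
\]
Let \(\mathcal M=\{|\calC\cap B_\ell|\geq\ell^{d/2+\gamma}\}\). We split according to whether \(0\in\calC\), and use (P4), \eqref{eq:C1} and~\eqref{eq:C2}:
\[
\Phi(\calE\setminus\mathcal M)\leq\sfe^{-m^\gamma}+\sfe^{-\ell^\gamma}\leq2\sfe^{-3t}\leq\tfrac18\sfe^{-t}.
\]
Consider the configurations \(\eta\in\calE\) of the edges inside \(B_{2m}\). Those with \(\Phi(\mathcal M\mid\eta)<1/2\) have total probability at most \(\sfe^{-t}/4\). The others therefore have total probability at least \(\sfe^{-t}/4\). There are at most \(2^{|B_{2m}|^2}\) of them, so one has probability at least \(\sfe^{-T(t)}\) if \(C_1\) is large enough. Let \(F\) be its set of open edges. Since \(\mathcal M\) is increasing, (P1) gives \(\Phi(\mathcal M\mid F\text{ open})\geq1/2\).
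\end{proof}

Next we bound \(I\) for two holes. Each hole changes the free energy by a large amount, but the bulk and surface contributions cancel in \(I\).

\begin{lemma}\label{lem:holes}
Let \(H_1,H_2\subset S\subset V\). Suppose that \(H_1\setminus H_2\) and \(H_2\setminus H_1\) are at distance at least \(\ell\geq3r_0\). If \(v^i\) denotes the weights of \(\Phi_{V,H_i}\), then
\[
I(v^1,v^2)\leq-2\log\Phi_V(S\cap\calC=\varnothing)+C|S|^2\sfe^{-(\ell/3)^\gamma}.
\]
\end{lemma}
\begin{proof}
Let \(Z^0(v)=Z(v)\phi_v(\calC=\varnothing)\) be the partition function with the edges at \(\gh\) deleted. Define \(I^0\) as \(I\), with \(Z^0\) in place of \(Z\). All four families of weights lie between those of \(\Phi_{V,S}\) and those of \(\Phi_V\). By (P1), and then (P5),
\[
I-I^0\leq2\log\frac{\Phi_{V,S}(\calC=\varnothing)}{\Phi_V(\calC=\varnothing)}\leq-2\log\Phi_V(S\cap\calC=\varnothing).
\]

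It remains to bound \(I^0\). For distinct edges \(e,f\) inside \(V\), write \(e\lra f\) if some cluster contains an endpoint of each. We claim that, for any weights \(v\leq w\),
\begin{equation}\label{eq:mixed}
\partial_{v_e}\partial_{v_f}\log Z^0(v)\leq\Phi^0_\beta(e\lra f).
\end{equation}
Let \(\phi\) be the measure with weights \(v\) in which \(e\), \(f\) and the edges at \(\gh\) are deleted. Let \(X_e=1\) if the endpoints of \(e\) are connected, and \(X_e=1/q\) otherwise. As a function of \((v_e,v_f)\), \(Z^0\) is proportional to
\[
1+\phi(X_e)v_e+\phi(X_f)v_f+\phi(X_{ef})v_ev_f,
\]
where \(X_{ef}\leq1\), and \(X_{ef}=X_eX_f\) unless \(e\lra f\). So the left-hand side of~\eqref{eq:mixed} is at most the positive part of \(\phi(X_{ef})-\phi(X_e)\phi(X_f)\). Now condition on the clusters of the endpoints of \(e\). This determines \(X_e\). If these clusters avoid \(f\), the conditional expectation of \(X_f\) is at most \(\phi(X_f)\), by (P1). Thus \(\phi(X_{ef})\leq\phi(X_e)\phi(X_f)+\phi(e\lra f)\). Since \(\phi\) is dominated by \(\Phi^0_\beta\), this proves~\eqref{eq:mixed}.

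Let \(E_1\) be the set of edges inside \(V\) that touch \(H_1\) but not \(H_2\), and define \(E_2\) symmetrically. Starting from \(v^\wedge\), give the edges \(e\in E_i\) the weights \(\tau_iw_e\). The four corners of the square \((\tau_1,\tau_2)\in[0,1]^2\) give the four partition functions in \(I^0\). Integrating~\eqref{eq:mixed} over this square yields
\[
I^0\leq\sum_{e\in E_1,\ f\in E_2}w_ew_f\,\Phi^0_\beta(e\lra f).
\]
If both edges have length less than \(\ell/3\), their endpoints are at distance at least \(\ell/3\), and \(\Phi^0_\beta(e\lra f)\leq2\sfe^{-(\ell/3)^\gamma}\) by~\eqref{eq:C1}. By~\eqref{eq:tail}, the other pairs contribute at most \(C|S|^2\sfe^{-c\ell}\).
\end{proof}

\subsection{Merging two holes}
Fix \(L\geq3\) and \(R\geq2L\). For a set \(A\) of lattice points of norm \(L\), put \(H(A,r)=\bigcup_{u\in A}B_r(u)\). Denote by \(\sfP(A,r,t)\) the statement
\[
\Phi_{B_{R+r},\,H(A,r)}(0\in\calC)\geq\sfe^{-t}.
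\]
By (P1) and (P2), it remains true if \(r\) is decreased or \(t\) is increased. Set \(a=2d^2/\gamma^3\).

\begin{lemma}\label{lem:merge}
Let \(t\geq r_0\log L\), \(\ell\geq t^a\) and \(4\ell\leq r\leq L\). Suppose that
\[
\Phi_{B_R}(B_{2L}\cap\calC=\varnothing)\geq\sfe^{-t}.
\]
Then \(\sfP(A_1,r,t)\) and \(\sfP(A_2,r,t)\) together imply \(\sfP(A_1\cup A_2,r-4\ell,t^a)\).
\end{lemma}
\begin{proof}
Let \(T=T(t)\), and let \(F_1,F_2\) be the seeds given by Lemma~\ref{lem:seed}. Define
\[
\pi_i(x)=\mathbf 1_{\{x\in B_\ell\}}\,\Phi_{B_{R+r},H(A_i,r)}(x\in\calC\mid F_i\text{ open}).
\]
We have \(\sum_{z\in B_{2\ell}}\sum_x\pi_1(x)\pi_2(x-z)\geq\ell^{d+2\gamma}/4\). So there is \(z\in B_{2\ell}\) with
\begin{equation}\label{eq:overlap}
\sum_{x\in B_\ell}\pi_1(x)\pi_2(x-z)\geq c\ell^{2\gamma}.
\end{equation}

We now place both systems in a common domain, the second one translated by \(z\). Let
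\[
V=B_{R+r-2\ell},\qquad H=H(A_1\cup A_2,r-3\ell),\qquad H_i=H\cap H(A_i,r-2\ell).
\]
Then \(V\subset B_{R+r}\cap B_{R+r}(z)\), \(H_1\subset H(A_1,r)\) and \(H_2\subset H(A_2,r)+z\). Consider
\[
\mu_1=\Phi_{V,H_1}(\,\cdot\mid F_1\text{ open}),\qquad\mu_2=\Phi_{V,H_2}(\,\cdot\mid F_2+z\text{ open}).
\]
By (P1) and (P2), both conditioning events have probability at least \(\sfe^{-T}\). For the same reason, \(\mu_1(x\in\calC)\geq\pi_1(x)\) and \(\mu_2(x\in\calC)\geq\pi_2(x-z)\) for \(x\in B_\ell\).

We have \(H_1\cup H_2=H\subset B_{2L}\), so \(\phi_\wedge=\Phi_{V,H}\). Points of \(H_1\setminus H_2\) are at distance less than \(r-3\ell\) from \(A_1\). Points of \(H_2\setminus H_1\) are at distance at least \(r-2\ell\) from \(A_1\). Hence Lemma~\ref{lem:holes} applies with \(S=B_{2L}\). As \(V\supset B_R\) and \(L\leq\sfe^t\), it gives \(I\leq2t+1\leq2T\).

Apply Theorem~\ref{thm:overlap} with \(B=B_\ell\) and \(n=|B_{m'}|\), where \(m'=(10T)^{1/\gamma}\). Its first term satisfies
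\[
\frac{n(I+2T)}{\log q}\leq Ct^{(2d/\gamma)(1+d/\gamma)}\leq c\ell^{2\gamma}-1,
\]
with \(c\) as in~\eqref{eq:overlap}, because \(\ell^{2\gamma}\geq t^{4d^2/\gamma^2}\). So its second term is at least \(1\). Thus, for some \(x\in B_\ell\),
\[
\Phi_{V,H}(x\in\calC\text{ or }|C_x|>n)\geq\sfe^{-4T}|B_\ell|^{-2}\geq\sfe^{-5T}.
\]
By (P4) and~\eqref{eq:C1}, \(\Phi_{V,H}(x\notin\calC,\ |C_x|>n)\leq\sfe^{-10T}\). Therefore
\[
\Phi_{V,H}(x\in\calC)\geq\sfe^{-6T}\geq\sfe^{-t^a}.
\]
Finally, translate by \(-x\). Since \(V-x\supset B_{R+r-4\ell}\) and \(H-x\supset H(A_1\cup A_2,r-4\ell)\), the lemma follows from (P1) and (P2).
\end{proof}

\subsection{Surrounding the origin}
Repeated merging shows that, where large holes are cheap, the boundary cluster is very unlikely to touch one.

\begin{lemma}\label{lem:surround}
Let \(N=|\calG|\) and \(b=4a^N\). Let \(u\in\Zd\), \(L=\|u\|\geq r_0^b\) and \(R\geq2L\). Then the inequalities
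\[
\Phi_{B_R}(B_{2L}\cap\calC=\varnothing)\geq L^{-r_0}\qquad\text{and}\qquad\Phi_{B_{R+L},B_L(u)}(0\in\calC)\geq L^{-r_0}
\]
cannot both hold.
\end{lemma}
\begin{proof}
Suppose that they do. Put \(t=r_0\log L\) and \(\ell=L/(16d^2N)\). Then \(t\leq L^{2/b}\), so \(t^{a^N}\leq\sqrt L\leq\ell\). By symmetry, \(\sfP(\{gu\},L,t)\) holds for every \(g\in\calG\). We add the points \(gu\) one at a time, using Lemma~\ref{lem:merge} at most \(N-1\) times. This gives
\begin{equation}\label{eq:allholes}
\sfP\bigl(\calG u,\,r,\,\sqrt L\bigr),\qquad r=L-4N\ell=L\Bigl(1-\frac1{4d^2}\Bigr).
\end{equation}

Let \(y\in\Zd\) have norm \(\tau L\), with \(\frac1{2d}\leq\tau\leq\frac1d\). Choose \(g\in\calG\) so that \(gu\) and \(y\) have matching signs and have their largest coordinates, in absolute value, at the same position. Then \(y\cdot gu\geq\|y\|_\infty\|u\|_\infty\geq\tau L^2/d\), and
\[
\|y-gu\|^2\leq L^2\Bigl(1+\tau^2-\frac{2\tau}d\Bigr)\leq L^2\Bigl(1-\frac3{4d^2}\Bigr)<r^2.
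\]
So \(H(\calG u,r)\) contains the whole shell \(\{\frac L{2d}\leq\|y\|\leq\frac Ld\}\). A connection from \(0\) to \(\gh\) must then use an edge of length at least \(L/(2d)\) touching \(B_L\). By (P3), this has probability at most \(CL^d\sfe^{-cL}<\sfe^{-\sqrt L}\), which contradicts~\eqref{eq:allholes}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}
Set \(\kappa=db+1\). For \(R'\geq1\), let \(K(R')\) be the largest integer \(K\in[1,R']\) such that
\[
\Phi_{B_{R'}}(B_K\cap\calC=\varnothing)\geq1/K,
\]
and let \(K(R')=0\) if there is none. By (P2), \(K(\cdot)\) is non-decreasing. The first step shows that a large empty ball doubles in size when the domain is enlarged by a comparable amount.

\begin{claim}\label{claim:double}
If \(K=K(R')\geq r_0^b\), then \(K(R'+8K)\geq2K\).
\end{claim}
\begin{proof}
Let \(R''=R'+8K\) and \(K'=K(R'')\), and suppose that \(K\leq K'<2K\). By maximality of \(K'\),
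\[
\Phi_{B_{R''}}\bigl(B_{K'}\cap\calC=\varnothing,\ B_{K'+1}\cap\calC\neq\varnothing\bigr)\geq\frac1{K'}-\frac1{K'+1}\geq\frac1{4K^2}.
\]
Take a union bound over the position of a point of \(\calC\) closest to \(0\). We find \(x\), with \(L=\|x\|\in[K,2K)\), such that
\[
\Phi_{B_{R''}}(x\in\calC,\ B_L\cap\calC=\varnothing)\geq cK^{-d-2}\geq L^{-r_0}.
\]
By (P5), \(\Phi_{B_{R''},B_L}(x\in\calC)\geq L^{-r_0}\). Let \(\tilde R=R''-2L\), so that \(\tilde R\geq R'+4K\geq2L\). Translating by \(-x\) and using (P2), we get
\[
\Phi_{B_{\tilde R+L},B_L(-x)}(0\in\calC)\geq L^{-r_0}.
\]
On the other hand, \(B_{2L}\) is covered by at most \(C\) balls \(B_K(y)\) with \(y\in B_{2L}\). For each of them, \(B_{R'}(y)\subset B_{\tilde R}\). By (P1) and (P2),
\[
\Phi_{B_{\tilde R}}(B_{2L}\cap\calC=\varnothing)\geq K^{-C}\geq L^{-r_0}.
\]
These two bounds contradict Lemma~\ref{lem:surround}.
\end{proof}

Now let \(R\geq r_0^\kappa\) satisfy \(\vartheta_\beta(R)\leq r_0^{-\kappa}\). The second step produces an empty ball of size comparable to the domain.

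\begin{claim}\label{claim:macro}
\(\Phi_{B_{18R}}(B_R\cap\calC=\varnothing)\geq1/(18R)\).
\end{claim}
\begin{proof}
Let \(K_*=\lceil r_0^b\rceil\). By (P2) and a union bound,
\[
\Phi_{B_{2R}}(B_{K_*}\cap\calC\neq\varnothing)\leq|B_{K_*}|\,\vartheta_\beta(R)\leq1/2.
\]
So \(K(2R)\geq r_0^b\). Define \(R_0=2R\), \(K_j=K(R_j)\) and \(R_{j+1}=R_j+8K_j\). Claim~\ref{claim:double} gives \(K_{j+1}\geq2K_j\). Let \(j\) be the first index with \(K_j\geq R\). Then \(\sum_{i<j}K_i\leq2R\), so \(R\leq K_j\leq R_j\leq18R\). The claim follows from the definition of \(K_j\) and (P2).
\end{proof}

The last step uses such balls to separate the origin from the boundary. Let \(V=B_{40R}\), and let \(\calE\) be the event that \(0\) is connected to \(B_{2R}^\comp\) by open edges inside \(B_{3R}\). The shell \(S=B_{22R}\setminus B_{21R}\) is covered by at most \(C\) balls \(B_R(y)\) with \(y\in S\). For each of them, \(B_{18R}(y)\subset V\setminus B_{3R}\). Condition on the edges inside \(B_{3R}\), and use (P1), (P2) and Claim~\ref{claim:macro}. This gives
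\[
\Phi_V(\calE,\ S\cap\calC=\varnothing)\geq(18R)^{-C}\,\Phi_V(\calE).
\]
On the event on the left, either \(0\notin\calC\), or an open edge of length at least \(R\) touches \(B_{21R}\). By (P3), (P4) and~\eqref{eq:C1}, its probability is at most \(\sfe^{-(2R)^\gamma}+CR^d\sfe^{-cR}\). Using (P3) once more,
\[
\vartheta_\beta(40R)\leq\Phi_V(\calE)+CR^d\sfe^{-cR}\leq R^{C}\bigl(\sfe^{-(2R)^\gamma}+\sfe^{-cR}\bigr)\leq\sfe^{-R^\gamma}.
\]
This proves Theorem~\ref{thm:criterion}.\qed

\section{Behavior at the transition point}\label{sec:main}

\subsection{From decay to cohesion}
If the boundary cluster had a small cutset, closing it would create a large finite cluster at little cost. The next lemma turns this into a lower bound on the volume. It is the only step that needs \(d\leq3\).

\begin{lemma}\label{lem:cohesion}
Let \(\beta\leq\betac\).
\begin{enumerate}
\item[(i)] Let \(d\leq3\) and \(\xi\geq2\). If \(\Phi^0_\beta(0\lra x)\leq\sfe^{-\|x\|/\xi}\) for all \(x\), then \(\beta\) is \((1/4,C\xi^8)\)-cohesive.
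\item[(ii)] Let \(d\geq2\) and \(\alpha\in(1-2/d,1)\). If \(\Phi^0_\beta(|C_0|\geq n)\leq\sfe^{-n^\alpha}\) for all large \(n\), then \(\beta\) is \((\gamma,r_0)\)-cohesive for some \(\gamma\) and \(r_0\).
\end{enumerate}
\end{lemma}
\begin{proof}
Fix \(V\supset B_{2r}\) and \(H\). For an integer \(j\in[1,r]\), let \(D_j\) be the cluster of \(0\) in the configuration inside \(B_j\). If \(0\in\calC\), then \(D_j\subset\calC\cap B_r\). Let \(X_j\) be the sum of \(w_e\) over the edges that touch \(D_j\) and are not inside \(B_j\). An edge \(e\) contributes to at most \(|e|+1\) of the \(X_j\). So~\eqref{eq:tail} gives
\begin{equation}\label{eq:Y}
Y_j:=X_1+\dots+X_j\leq C|D_j|.
\end{equation}
Given the configuration inside \(B_j\), the edges counted in \(X_j\) are all closed with probability at least \(\sfe^{-X_j}\), by (P3). In that case \(C_0=D_j\) and \(0\notin\calC\). By (P4), for every increasing family \(\mathcal Q\) of vertex sets and every \(h\geq0\),
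\begin{equation}\label{eq:cut}
\Phi_{V,H}(D_j\in\mathcal Q,\ X_j\leq h)\leq\sfe^h\,\Phi^0_\beta(C_0\in\mathcal Q).
\end{equation}

(i) For \(r\geq C\xi^8\),
\[
\Phi^0_\beta(0\lra B_{r/4}^\comp)\leq C\xi^3\sfe^{-r/(8\xi)}\leq\sfe^{-2r^{4/5}},
\]
which gives~\eqref{eq:C1}. Suppose that \(0\in\calC\) and that no open edge of length at least \(r/4\) touches \(B_{r/4}\). Then \(D_j\not\subset B_{r/4}\) for all \(j\in[r/2,r]\). Apply~\eqref{eq:cut} with \(h=r^{4/5}\). Outside an event of probability at most
\[
r\sfe^{-r^{4/5}}+Cr^d\sfe^{-cr}\leq\sfe^{-r^{1/4}},
\]
the event \(0\in\calC\) therefore implies \(X_j>r^{4/5}\) for all these \(j\). By~\eqref{eq:Y}, we then have \(|\calC\cap B_r|\geq cr^{9/5}\geq r^{d/2+1/4}\). This is~\eqref{eq:C2}.

(ii) Choose \(0<\gamma<\min(\frac\alpha2,\frac1{1-\alpha}-\frac d2)\), and let \(r\) be large. Outside an event of probability \(Cr^d\sfe^{-c\sqrt r}\), no open edge of length at least \(\sqrt r\) touches \(B_r\). In that case \(0\lra B_r^\comp\) forces \(|C_0|\geq\sqrt r\), which gives~\eqref{eq:C1}. Likewise, \(0\in\calC\) forces \(|D_j|\geq\sqrt r/2\) for all \(j\in[r/2,r]\).

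Apply~\eqref{eq:cut} with \(\mathcal Q=\{D:|D|\geq n\}\) and \(h=n^\alpha/2\), and sum over \(j\) and over \(n\geq\sqrt r/2\). Outside an event of total probability at most \(\sfe^{-r^\gamma}\), the event \(0\in\calC\) implies
\[
Y_j-Y_{j-1}=X_j>\tfrac12|D_j|^\alpha\geq cY_j^\alpha\qquad\text{for all }j\in[r/2,r].
\]
By concavity, \(Y_j^{1-\alpha}-Y_{j-1}^{1-\alpha}\geq(1-\alpha)Y_j^{-\alpha}(Y_j-Y_{j-1})\geq c\). Summing over \(j\) and using~\eqref{eq:Y}, we obtain \(|\calC\cap B_r|\geq cr^{1/(1-\alpha)}\geq r^{d/2+\gamma}\).
\end{proof}

\subsection{A lower bound at the transition point}
The following estimate is standard; a similar recursion appears in~\cite[Section~4]{AOV}.

\begin{lemma}\label{lem:lower}
For all large \(R\), \(\vartheta_{\betac}(R)\geq R^{-2d}\).
\end{lemma}
\begin{proof}
Let \(\beta\leq\betac+1\) and work under \(\Phi_{B_{6R}}\). Suppose that \(0\in\calC\) and that no open edge of length at least \(R\) touches \(B_{5R}\). Then, for some \(y\in B_{4R}\setminus B_{3R}\), both \(0\lra B_R^\comp\) and \(y\lra B_R(y)^\comp\) occur using edges of length less than \(R\). The first of these events depends only on edges not touching \(B_R(y)\). By (P2) and (P3),
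\[
\vartheta_\beta(6R)\leq CR^d\bigl(\vartheta_\beta(R)^2+\sfe^{-cR}\bigr).
\]
For large \(R\), the inequality \(\vartheta_\beta(R)<R^{-2d}\) thus passes from \(R\) to \(6R\), and so implies \(\Phi^1_\beta(0\lra\infty)=0\). If it held at \(\betac\), it would hold at some \(\beta>\betac\) by continuity. This is impossible.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:volume}}
We may assume that \(\alpha<1\). By Lemma~\ref{lem:cohesion}(ii), \(\betac\) is \((\gamma,r_0)\)-cohesive for some \(\gamma\) and some \(r_0\geq r_*\). If \(m^*=0\), then \(\vartheta_{\betac}(R)\leq r_0^{-\kappa}\) for all large \(R\). Theorem~\ref{thm:criterion} then gives \(\vartheta_{\betac}(40R)\leq\sfe^{-R^\gamma}\) for all large \(R\), contradicting Lemma~\ref{lem:lower}.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
Let \(\beta=\betac-\varepsilon\) and \(R=\varepsilon^{-1/6}\), with \(\varepsilon\) small. Since \(\nu_\beta\) is a \(\calG\)-invariant norm,
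\[
\nu_\beta(e_1)\|x\|_\infty\leq\nu_\beta(x)\leq\nu_\beta(e_1)\|x\|_1.
\]
Put \(\xi=\max(2,\sqrt d/\nu_\beta(e_1))\). Then \(\Phi^0_\beta(0\lra x)\leq\sfe^{-\|x\|/\xi}\). Also, \(\nu_\beta(s)\leq C/\xi\) for all \(s\in\mathbb S^{d-1}\), because \(\nu_\beta(e_1)\leq\nu_{\betac/2}(e_1)\leq C\). By Lemma~\ref{lem:cohesion}(i), \(\beta\) is \((1/4,r_0)\)-cohesive with \(r_0=C\xi^8\geq r_*\).

The graph associated with \(B_{40R}\) has at most \(CR^6=C/\varepsilon\) edges. Each weight at \(\beta\) lies between \(1-C\varepsilon\) and \(1\) times the corresponding weight at \(\betac\). Together with Lemma~\ref{lem:lower}, this gives
\[
\vartheta_\beta(40R)\geq(1-C\varepsilon)^{C/\varepsilon}\,\vartheta_{\betac}(40R)\geq cR^{-6}>\sfe^{-R^{1/4}}.
\]
So the conclusion of Theorem~\ref{thm:criterion} fails. Hence either \(R<r_0^\kappa\), or \(r_0^{-\kappa}<\vartheta_\beta(R)\leq\vartheta_{\betac}(R)\). By Lemma~\ref{lem:lower}, \(1/R\leq\vartheta_{\betac}(R)^{1/6}\). In both cases, therefore, \(r_0^{-\kappa}\leq\vartheta_{\betac}(R)^{1/6}\), and
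\[
\nu_\beta(s)\leq C/\xi\leq C\,\vartheta_{\betac}(R)^{1/(48\kappa)}.
\]
This is the first inequality, with \(\delta=1/(48\kappa(3,1/4))\). The second follows by letting \(\varepsilon\downarrow0\).\qed

\end{document}
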